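\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}.\alph{subsection}}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\thesubsection) #1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\End}{\mathit{End}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\Tw}{\mathit{Tw}}
\newcommand{\Symp}{\mathit{Symp}}
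\renewcommand{\hom}{\mathit{hom}}

\title[Burau representations]{Burau representations of symplectic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Burau-type representation of the entire compactly supported symplectic mapping class group, for a class of manifolds which includes the Milnor fibres of all isolated compound Du Val singularities of dimension at least three. Its determinant counts Dehn twists. In particular, the symplectic monodromy of these singularities splits on first homology.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

An isolated hypersurface singularity, with Milnor fibre $M$, gives rise to a monodromy homomorphism from the fundamental group of the complement of its discriminant to $\pi_0\Symp_c(M)$. On the first of these groups, the linking number with the discriminant counts Dehn twists. It is far from clear that this count should make sense on the second group. For curves it usually does not, since mapping class groups of genus at least three are perfect. In real dimension four, Oba \cite{oba} found a Weinstein domain in which a product of four Dehn twists is isotopic to a product of six, and Avdek \cite{avdek} found further relations between positive products.

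Keating, Smith and Wemyss ask whether the monodromy homomorphism splits in complex dimension $n \geq 2$ \cite[Question 3.11]{ksw}. They single out the failure of the count as an obstruction for $n=1$, and they prove splitting for singularities of type $A$ with $n \geq 3$. For type $A$ with $n=2$, monodromy is an isomorphism \cite{evans,wu}. These results rest on classifications, of stability conditions and of Lagrangian spheres, which are not available for general singularities.

Here, we answer the abelianized form of the question, affirmatively, for every isolated compound Du Val singularity of dimension $n \geq 3$. This class contains all Gorenstein terminal threefold singularities, as well as the double suspension of any isolated hypersurface singularity in at least two variables. We show that there is a homomorphism $\pi_0\Symp_c(M) \rightarrow \bZ$ which takes the value $1$ on the Dehn twist along every Lagrangian sphere. It is obtained from the determinant of a representation over $\bZ[q,q^{-1}]$, and the derivative of that representation at $q=1$ gives a Johnson homomorphism for smoothly trivial symplectomorphisms.

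Deformations of the Picard-Lefschetz formula go back to Givental \cite{givental}. They were related to Floer cohomology, for type $A$, by Khovanov and Seidel \cite{ks}, and more generally by Seidel and Solomon \cite{ss}. We use Seidel's weight gradings on Fukaya categories, and his theorem that rigid objects admit such gradings \cite{s12,s15}. That theory already describes how a Dehn twist acts. Our task is to deal with an arbitrary symplectomorphism, which has no evident reason to respect weights. We do so by placing it on the middle sheet of a five-fold branched cover, and measuring its effect by means of Lagrangian spheres on the outer sheets, which it leaves untouched. No classification of objects or autoequivalences is needed.

The full question of \cite{ksw} is not settled here: we do not construct a retraction onto the fundamental group itself. We also say nothing about singularities which are not compound Du Val, or about surfaces of types $D$ and $E$.

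The paper is arranged as follows:
\begin{itemize} \itemsep0.5em
\item Section \ref{sec:results} states the main theorem in terms of matrices, and draws the consequences for Milnor fibres.
\item Section \ref{sec:algebra} contains the algebra, which concerns a directed $A_\infty$-category formed by repeating one collection of objects five times.
\item Section \ref{sec:fukaya} constructs the representation (the main step is in Section \ref{subsec:proof}), and verifies its hypothesis for compound Du Val singularities.
\end{itemize}

\section{Counting Dehn twists}\label{sec:results}

\subsection{Weights}
We use exact symplectic manifolds with corners, exact Lefschetz fibrations, and Fukaya categories $\cF(\cdot)$ as in \cite{s08}. Canonical bundles are trivialized, and Fukaya categories are $\bZ$-graded with coefficients in $\bC$. We write $\Symp_c$ for the group of symplectomorphisms with compact support in the interior. Dehn twists may be taken with respect to any framing.

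A \emph{weight grading} on a strictly unital $A_\infty$-category is a second $\bZ$-grading of the morphism spaces, which is preserved by all operations and gives weight $0$ to the units. In \cite{s15}, this is called a naive $\bC^*$-action. For a finite-dimensional vector space $H$ graded by degree $i$ and weight $w$, put
\[
\chi_q(H) = \sum_{i,w} (-1)^i q^w \dim H^{i,w}.
\]
If Floer cohomology carries weights, the $q$-intersection number is $L \cdot_q L' = \chi_q(\HF^*(L,L'))$. A superscript $*$ denotes the substitution $q \mapsto q^{-1}$, combined with transposition in the case of matrices and vectors. The next observation is from \cite[Section 1.c and Lemma 4.5]{s15}.

\begin{lemma}\label{th:duality}
Let $L,L'$ be Lagrangian $d$-spheres whose Floer cohomology groups carry weights compatible with the product. Let $w(L)$ be the weight of $\HF^d(L,L)$. Then
\[
L' \cdot_q L = (-1)^d q^{w(L)} (L \cdot_q L')^*.
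\]
If $\HF^*(L,L') \neq 0$, then $w(L) = w(L')$.
\end{lemma}

\begin{proof}
The products of $\HF^*(L,L')$ and $\HF^{d-*}(L',L)$, with values in $\HF^d(L,L)$ or in $\HF^d(L',L')$, are perfect pairings which preserve weights. The first pairing gives the formula. In the nonzero case, both $w(L)$ and $w(L')$ equal the sum of the highest weight of one group and the lowest weight of the other.
\end{proof}

\begin{definition}\label{th:weights}
A finite collection of graded Lagrangian $d$-spheres $V^1,\dots,V^m$ with Spin structures (repetitions allowed) \emph{admits weights} if the following holds. The full subcategory of the Fukaya category with these objects is quasi-isomorphic to a strictly unital $A_\infty$-category $\cB$, with finite-dimensional morphism spaces and a weight grading, such that $w(V^k) = 1$ for all $k$.
\end{definition}

\subsection{The representation}
Our general result concerns the following situation.

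\begin{setup}\label{th:setup}
Let $\pi: E \rightarrow D$ be an exact symplectic Lefschetz fibration over a disc, with $\dim E = 2n \geq 4$, and with fibre $F$. Assume that a basis of vanishing cycles $V^1,\dots,V^m \subset F$ admits weights, and fix a choice of $\cB$.
\end{setup}

Define $m \times m$ matrices $A$ and $B$ over $\bZ[q,q^{-1}]$ as follows: $B_{ij} = V^i \cdot_q V^j$, and $A$ is upper triangular, with $A_{ii} = 1$ and $A_{ij} = B_{ij}$ for $i<j$. By Lemma \ref{th:duality},
\begin{equation}\label{eq:ab}
B = A - (-1)^n q A^*, \qquad B^* = -(-1)^n q^{-1} B.
\end{equation}
The Lefschetz thimbles identify $H_n(E,F)$ with $\bZ^m$. We denote the standard basis vectors by $e_k$.

\begin{theorem}\label{th:main}
In Setup \ref{th:setup}, there is a homomorphism
\[
\rho: \pi_0\Symp_c(E) \longrightarrow \mathit{GL}_m(\bZ[q,q^{-1}])
\]
with the following properties.
\begin{itemize} \itemsep0.3em
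\item[(i)] $\rho(\phi)^* A \rho(\phi) = A$ and $B\rho(\phi) = B$.
\item[(ii)] Setting $q=1$ recovers the action on $H_n(E,F)$.
\item[(iii)] For every graded Lagrangian sphere $L \subset E$, there is an $l \in \bZ[q,q^{-1}]^m$, which reduces to $[L]$ at $q=1$, such that
\[
l^* A l = 1 + (-1)^n q, \qquad \rho(\tau_L) = I - l\, l^* A.
\]
\end{itemize}
\end{theorem}

\begin{example}
Let $E$ be the Milnor fibre of type $A_{m-1}$, fibred with fibre $T^*S^{n-1}$. All vanishing cycles are the zero-section, so $B_{ij} = 1-s$, where $s = (-1)^n q$. The $k$-th standard sphere has $l = e_{k+1} - e_k$. Its Dehn twist acts by
\[
e_k \longmapsto e_{k+1}, \qquad e_{k+1} \longmapsto s e_k + (1-s) e_{k+1},
\]
and fixes the other basis vectors. This is the unreduced Burau representation of the braid group.
\end{example}

\begin{corollary}\label{th:count}
In Setup \ref{th:setup}, there is a homomorphism $N: \pi_0\Symp_c(E) \rightarrow \bZ$ such that $N(\tau_L) = 1$ for every Lagrangian sphere $L$.
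\end{corollary}

\begin{proof}
The determinant of $\rho(\phi)$ is a unit, hence of the form $\pm q^{N(\phi)}$. By (iii), $\det \rho(\tau_L) = 1 - l^*Al = -(-1)^n q$.
\end{proof}

\subsection{Milnor fibres}
An isolated hypersurface singularity $f: (\bC^{n+1},0) \rightarrow (\bC,0)$ is called \emph{compound Du Val} if its restriction to a general three-dimensional linear subspace is of type $ADE$. This holds whenever the Hessian of $f$ has rank at least $2$. For $n=3$, these are exactly the Gorenstein terminal singularities \cite{reid}. The following is proved in Section \ref{subsec:examples}.

\begin{proposition}\label{th:cdv}
Let $f$ be an isolated compound Du Val singularity, with either $n \geq 3$, or $n = 2$ and $f$ of type $A$. Then its Milnor fibre is, up to deformation, the total space of a fibration as in Setup \ref{th:setup}.
\end{proposition}

Deformation does not affect $\pi_0\Symp_c$, which depends only on the Liouville completion.

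\begin{theorem}\label{th:milnor}
Let $f$ be as in Proposition \ref{th:cdv}, with Milnor fibre $M$ and Milnor number $\mu$.
\begin{itemize} \itemsep0.3em
\item[(i)] The monodromy homomorphism, from the fundamental group of the discriminant complement of a miniversal unfolding to $\pi_0\Symp_c(M)$, is split injective on first homology.
\item[(ii)] No Dehn twist is a proper power in $\pi_0\Symp_c(M)$, and no nonzero power of a Dehn twist is a product of commutators.
\item[(iii)] Any two factorizations of an element of $\pi_0\Symp_c(M)$ into positive Dehn twists have the same length. For the monodromy of $f$, that length is $\mu$.
\end{itemize}
\end{theorem}

\begin{proof}
The discriminant is irreducible \cite{agv}, so the first homology of its complement is $\bZ$, generated by a meridian. The monodromy of a meridian is a Dehn twist. Hence $N$ is a left inverse on first homology. Parts (ii) and (iii) follow by applying $N$, and by recalling that a Morsification expresses the monodromy of $f$ as a product of $\mu$ twists.
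\end{proof}

By (iii), the Euler characteristic of an exact Lefschetz fibration over the disc with fibre $M$ is determined by its boundary monodromy. Our last application uses more of $\rho$ than its determinant.

\begin{corollary}\label{th:johnson}
In the situation of Theorem \ref{th:milnor}, suppose that $n$ is even. Then the kernel $\mathcal T$ of $\pi_0\Symp_c(M) \rightarrow \pi_0\mathit{Diff}_c(M)$ surjects onto $\bZ^{\mu(\mu+1)/2}$.
\end{corollary}

\begin{proof}
On $\mathcal T$ we have $\rho|_{q=1} = I$. Therefore $J = (d\rho/dq)|_{q=1}$ is a homomorphism from $\mathcal T$ to the additive group of integer matrices. For even $n$, a Dehn twist has finite order in $\pi_0\mathit{Diff}_c$ \cite{krw}, so $\tau_L^{2k} \in \mathcal T$ for some $k>0$. Theorem \ref{th:main}(iii) gives $\rho(\tau_L^2) = I + (q-1)\, l\, l^*A$, hence
\[
J(\tau_L^{2k}) = k\, [L][L]^T A|_{q=1}.
\]
The matrix $A|_{q=1}$ is invertible. Moreover, $H_n(M)$ injects into $H_n(E,F)$, because $F$ is itself a Milnor fibre, of complex dimension $n-1$. It is therefore enough to show that the tensors $[L] \otimes [L]$ span $\mathit{Sym}^2 H_n(M;\bQ)$.

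Let $\beta$ be a symmetric bilinear form such that $\beta(\delta,\delta) = 0$ for every class $\delta$ of a Lagrangian sphere. Normalize the intersection form so that $\delta \cdot \delta = 2$. If $\delta,\delta'$ are two such classes, then so is $\delta' - (\delta \cdot \delta')\delta$. Hence $\delta \cdot \delta' \neq 0$ implies $\beta(\delta,\delta') = 0$.

Now take a distinguished basis of vanishing cycles of $f$. Its Dynkin diagram is connected \cite{agv}. Let $\delta_0,\dots,\delta_r$ be a shortest path between two vertices. Put $v_1 = \delta_1$, and let $v_j$ be the reflection of $v_{j-1}$ in $\delta_j$. Each $v_j$ is the class of a Lagrangian sphere. Since the path has no chords, $v_j - v_{j-1}$ is a nonzero multiple of $\delta_j$, and $\delta_0 \cdot v_j = \delta_0 \cdot \delta_1 \neq 0$. Thus $\beta(\delta_0,v_j) = 0$ for all $j$, and so $\beta(\delta_0,\delta_r) = 0$. This proves that $\beta = 0$.
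\end{proof}

The bound is attained for the $A_\mu$ surface, where $\mathcal T$ is the pure braid group on $\mu+1$ strands \cite{evans,wu}.

\section{Algebraic preliminaries}\label{sec:algebra}

\subsection{Weighted twisted complexes}
Let $\cA$ be a directed $A_\infty$-category with objects $X^1,\dots,X^m$ and a weight grading. We write $\hom$ for morphism complexes in $\Tw(\cA)$, and $\Hom^*$, $\End^*$ for their cohomology. The symbol $\cong$ means isomorphism in $H^0(\Tw(\cA))$, disregarding weights.

A \emph{weighted twisted complex} is a twisted complex $C = \bigoplus_k U_k \otimes X^k$, in which the finite-dimensional graded vector spaces $U_k$ also carry weights, and the differential has weight $0$. Its class is $[C] = \sum_k \chi_q(U_k) e_k$. Morphism spaces between such complexes inherit weights, and
\begin{equation}\label{eq:euler}
C \cdot_q C' = \chi_q(\Hom^*(C,C')) = [C]^* A\, [C'],
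\end{equation}
where $A_{ij} = X^i \cdot_q X^j$. Since $A$ is invertible, $[C]$ is invariant under isomorphisms of weight $0$, and vanishes if $C \cong 0$.

\begin{lemma}\label{th:lift}
\begin{itemize} \itemsep0.3em
\item[(i)] A twisted complex with $\End^0 = \bC$ and $\End^1 = 0$ is isomorphic to a weighted one.
\item[(ii)] If $C \cong C'$ are both weighted, and $\End^0(C) = \bC$, then there is an isomorphism of weight $0$ between $C'$ and a unique weight shift of $C$. In particular, $[C'] = q^s[C]$ for some $s$.
\item[(iii)] $H^0(\Tw(\cA))$ is split-closed.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 3.4]{s15}, whose obstruction class lies in $\End^1$. For (ii), the space $\Hom^0(C,C')$ is one-dimensional, hence has a single weight. Part (iii) follows from \cite[Proposition 2.3]{s15}, which says that every $\cA$-module with finite-dimensional cohomology comes from a twisted complex.
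\end{proof}

The twist $T_C(Z)$ is the cone of the evaluation map $\hom(C,Z) \otimes C \rightarrow Z$. If $C$ and $Z$ are weighted then so is the twist, and its class is $[Z] - (C \cdot_q Z)[C]$. Iterating this, for weighted complexes $C^1,\dots,C^r$, gives
\begin{equation}\label{eq:iterate}
[T_{C^1} \cdots T_{C^r}(Z)] = [Z] - \sum_i c_i [C^i], \qquad \text{where } \; c_i + \sum_{j>i} (C^i \cdot_q C^j)\, c_j = C^i \cdot_q Z.
\end{equation}

\subsection{Five sheets}
Let $\cB$ be as in Setup \ref{th:setup}. Only the following properties matter in this section: $\cB$ is strictly unital, has finite-dimensional morphism spaces and a weight grading, and $H^*(\hom_\cB(V^k,V^k))$ is spanned by the unit and by one class of degree $n-1 \geq 1$ and weight $1$.

Let $\cA$ be the directed subcategory associated to $(V^1,\dots,V^m)$, with objects $X^k$. Let $\hat\cA$ be the directed subcategory associated to five consecutive copies of that sequence. Its objects are $X^k_a$, where $a \in \{0,\dots,4\}$ is called the \emph{sheet}, and
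\[
\hom_{\hat\cA}(X^i_a,X^j_b) = \begin{cases} \hom_\cB(V^i,V^j) & a<b, \\ \hom_\cA(X^i,X^j) & a=b, \\ 0 & a>b. \end{cases}
\]
Discarding all sheets other than the $a$-th defines a strict, weight-preserving functor
\[
p_a: \Tw(\hat\cA) \longrightarrow \Tw(\cA).
\]
Any twisted complex $C$ over $\hat\cA$ has a filtration whose graded pieces are the $p_aC$, placed on their respective sheets; the later sheets form subcomplexes. We say that $C$ is \emph{supported} on a set of sheets if $p_aC \cong 0$ for all other $a$. If $C$ is weighted, write $c_a = [p_aC]$. Then \eqref{eq:euler} becomes
\begin{equation}\label{eq:blocks}
C \cdot_q C' = \sum_a c_a^* A c'_a + \sum_{a<b} c_a^* B c'_b.
\end{equation}
The filtration also shows that $p_a$ induces isomorphisms
\begin{equation}\label{eq:extreme}
\begin{aligned}
& \Hom^*(X^i_a,C) \cong \Hom^*(X^i,p_aC) && \text{if $p_bC \cong 0$ for all $b>a$,} \\
& \Hom^*(C,X^i_a) \cong \Hom^*(p_aC,X^i) && \text{if $p_bC \cong 0$ for all $b<a$.}
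\end{aligned}
\end{equation}
Hence, if $\Hom^*(X^i_b,C) = 0$ for all $i$ and all $b \geq a$, then $p_bC \cong 0$ for $b \geq a$. In the same way, if $\Hom^*(C,X^i_b) = 0$ for all $i$ and all $b \leq a$, then $p_bC \cong 0$ for $b \leq a$.

\subsection{Cones between neighbouring sheets}
For $1 \leq a \leq 4$, define weighted twisted complexes
\[
S^k_a = \mathit{Cone}(X^k_{a-1} \longrightarrow X^k_a),
\]
where the morphism is the unit of $V^k$. The complex $\hom(S^i_a,S^j_a)$ is the cone, shifted by $[-1]$, of the map
\begin{equation}\label{eq:cones}
\hom_\cA(X^i,X^j) \oplus \hom_\cA(X^i,X^j) \longrightarrow \hom_\cB(V^i,V^j)
\end{equation}
which on each summand is the inclusion, up to sign. This has two consequences. First, $\End^*(S^k_a)$ is spanned by the unit and by a class of degree $n$ and weight $1$. Secondly, for $i<j$, both $p_{a-1}$ and $p_a$ map $\Hom^*(S^i_a,S^j_a)$ isomorphically onto $\Hom^*(X^i,X^j)$.

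Given a twisted complex $C$, let $h^+(C)$ be the right module $\hom(-,C)$ over the full subcategory with objects $S^k_4$. Similarly, let $h^-(C)$ be the left module $\hom(C,-)$ over the full subcategory with objects $S^k_1$.

\begin{lemma}\label{th:detect}
For complexes with $p_4C \cong 0$, the object $p_3C$ can be recovered functorially from $h^+(C)$. For complexes with $p_0C \cong 0$, the object $p_1C$ can be recovered functorially from $h^-(C)$.
\end{lemma}

\begin{proof}
We have $p_3S^k_4 = X^k[1]$. By the second consequence of \eqref{eq:cones}, $p_3$ is a quasi-isomorphism from the directed subcategory on the $S^k_4$ to that on the $X^k[1]$, which is a copy of $\cA$. If $p_4C \cong 0$, then by \eqref{eq:extreme},
\[
p_3: \hom(S^i_4,C) \longrightarrow \hom(X^i[1],p_3C)
\]
is a quasi-isomorphism. So the restriction of $h^+(C)$ to the directed subcategory is naturally quasi-isomorphic to the pullback of the Yoneda module of $p_3C$. Both the Yoneda embedding and pullback by a quasi-isomorphism are cohomologically full and faithful. The second statement is dual, using $p_1S^k_1 = X^k$.
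\end{proof}

\begin{lemma}\label{th:push}
Let $Z$ be supported on sheets $\{1,2\}$, with $p_1Z \cong X^j[1]$, and with $\Hom^*(X^i_0,Z) = 0$ for all $i$. Put $W = T_{S^1_3} \cdots T_{S^m_3}(Z)$. Then $W$ is supported on sheets $\{1,3\}$, and $\End^0(p_3W) \cong \End^0(W)$.
\end{lemma}

\begin{proof}
The group $\Hom^*(S^i_3,Y)$ vanishes in the following cases: $Y = X^k_1$; $Y = X^k_2$ with $k<i$; and $Y = X^k_3$ with $k>i$. In addition, $\Hom^*(S^k_3,X^k_2)$ is one-dimensional, and $T_{S^k_3}(X^k_2) \cong X^k_3$. Therefore the exact functor $T_{S^1_3} \cdots T_{S^m_3}$ fixes each $X^k_1$, and takes $X^k_2$ to $X^k_3$. This gives the statement about supports, together with an exact triangle
\[
X^j_1 \stackrel{u}{\longrightarrow} Y \longrightarrow W \longrightarrow X^j_1[1],
\]
where $Y$ is $p_3W$ placed on sheet $3$.

The functor $\Hom^*(X^j_0,-)$ vanishes on $Z$ and on all $S^i_3$, hence on $W$. So it takes $u$ to an isomorphism, and in particular $u \neq 0$. The complexes $\hom(X^j_1,Y)$ and $\hom(X^j_0,Y)$ are identical. Hence
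\[
\Hom^*(X^j_1,Y) \cong \Hom^*(X^j_0,X^j_1) \cong H^*(S^{n-1};\bC),
\]
with the degree zero part spanned by $u$. It follows that $\Hom^*(X^j_1,W)$ is concentrated in degree $n-1 \geq 1$. Applying $\Hom^*(-,W)$ to the triangle now gives $\End^0(W) \cong \Hom^0(Y,W)$. The last group is $\End^0(Y)$, since $\Hom^*(Y,X^j_1) = 0$.
\end{proof}

\section{Fukaya categories}\label{sec:fukaya}

\subsection{A five-fold cover}
We work in Setup \ref{th:setup}. The Liouville flow, for a fixed negative time, maps $E$ into the interior of $E^* = \pi^{-1}(D^*)$, for a slightly smaller disc $D^*$ containing all critical values. Conjugation by that flow is a homomorphism $\Symp_c(E) \rightarrow \Symp_c(E^*)$. It preserves isotopy classes in $E$, and takes Dehn twists to Dehn twists. So it is enough to construct $\rho$ on $\pi_0\Symp_c(E^*)$.

Up to homotopy, $E^*$ is $F$ with $n$-cells attached, so that $H^1(E^*,\partial E^*) \cong H_{2n-1}(E^*) = 0$. Therefore, any $\phi \in \Symp_c(E^*)$ is exact, with a primitive that vanishes near the boundary. For the same reason, it has a unique grading which is trivial near the boundary. We always use that grading.

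Take a point of $D \setminus D^*$ near the base point, through which we let all vanishing paths pass. After a modification over a small neighbourhood of that point, the symplectic connection is flat there. Let $\hat D \rightarrow D$ be the five-fold cyclic cover branched at that point, and let $\hat\pi: \hat E \rightarrow \hat D$ be the pullback fibration, with a two-form from the base added near the branch fibre. (The corresponding double cover appears in \cite[Section 18]{s08} and \cite[Section 4.c]{s15}.)

The preimage of $D^*$ consists of five discs $D_0,\dots,D_4$. The lifts of the vanishing paths form a star with $5m$ arms, centred at the branch point. Continue all of them to $\partial\hat D$, through the gap between the arms of $D_4$ and those of $D_0$. This gives a basis of vanishing paths $\gamma^k_a$ for $\hat\pi$, with thimbles $\Delta^k_a$. The vanishing cycles are five copies of $(V^1,\dots,V^m)$.

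For $1 \leq a \leq 4$, join the $k$-th arm of $D_{a-1}$ to the $k$-th arm of $D_a$. Push the resulting path slightly off the centre, into the sector between these two arms. By flatness, the outcome $\sigma^k_a$ is a matching path. Let $\Sigma^k_a \subset \hat E$ be its matching sphere. The path $\sigma^k_a$ is disjoint from $D_b$ and from all $\gamma^i_b$, whenever $b \notin \{a-1,a\}$.

We need three results from \cite{s08}; see \cite[Lemmas 4.9 and 4.12]{s15} for the first two in the present notation.
\begin{itemize} \itemsep0.3em
\item There is a cohomologically full and faithful functor $\cK: \cF(\hat E) \rightarrow \Tw(\hat\cA)$, such that
\begin{equation}\label{eq:thimbles}
\Hom^*(X^k_a,\cK L) \cong \HF^*(\Delta^k_a,L), \qquad \Hom^*(\cK L,X^k_a) \cong \HF^*(L,\Delta^k_a)
\end{equation}
\cite[Corollary 18.25]{s08}.
\item For suitable gradings, $\cK\Sigma^k_a \cong S^k_a$ \cite[Proposition 18.21]{s08}.
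\item For a Lagrangian sphere $L$, one has $\cK(\tau_L L') \cong T_{\cK L}(\cK L')$ \cite[Corollary 17.17]{s08}.
\end{itemize}
Since $n \geq 2$, Lemma \ref{th:lift} shows that the image of any Lagrangian sphere has a weighted representative, unique up to weight shift. We also know that $w(\Sigma^k_a) = 1$.

\subsection{Symplectomorphisms of the middle sheet}
Identify $E^*$ with $\hat\pi^{-1}(D_2)$. Extending by the identity, each $\phi \in \Symp_c(E^*)$ becomes an exact graded symplectomorphism of $\hat E$, and so induces an autoequivalence of $\cF(\hat E)$.

\begin{lemma}\label{th:support}
The complex $\cK(\phi\Sigma^k_2)$ is supported on sheets $\{1,2\}$, and $\cK(\phi\Sigma^k_3)$ is supported on sheets $\{2,3\}$. For $L \subset E^*$, the complex $\cK L$ is supported on sheet $2$. In all three cases, $\Hom^*(X^i_0,-)$ vanishes for every $i$.
\end{lemma}

\begin{proof}
The sphere $\phi\Sigma^k_a$ lies over $\sigma^k_a \cup D_2$, and $L$ lies over $D_2$. In each case, the Lagrangian is disjoint from the thimbles of all sheets not listed. Now apply \eqref{eq:thimbles}, and the observation following \eqref{eq:extreme}.
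\end{proof}

\begin{lemma}\label{th:local}
The restriction of the autoequivalence $\phi$ to the full subcategory with objects $\Sigma^k_4$ is isomorphic to the inclusion. The same holds for the $\Sigma^k_1$.
\end{lemma}

\begin{proof}
Recall from \cite[Section 10]{s08} how the autoequivalence is defined. The map $\phi$ identifies the Fukaya category with the one defined by pushed-forward perturbation data. One then compares the two choices of data by means of a category that contains two copies of each object.

Take a disc $D^+$ in the interior of $\hat D$, which is disjoint from $D_2$ and contains the $\sigma^k_4$ in its interior. For tuples of the spheres $\Sigma^k_4$, choose data whose Hamiltonian terms are supported over $D^+$, and whose almost complex structures make $\hat\pi$ holomorphic away from $D^+$. The pushed-forward data differ from these only over $D_2$. Choose the data for mixed tuples so that they, too, differ from these only over $D_2$.

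Let $u$ be a Floer strip or polygon for any of these data. Over the connected set $\Omega = \hat D \setminus (D^+ \cup D_2)$, the map $\hat\pi \circ u$ is holomorphic. It is also proper there, because the boundary values and limits of $u$ lie over $D^+$. Its degree is zero, because $u$ stays away from $\partial\hat E$. Hence $\hat\pi \circ u$ avoids $\Omega$, and by connectedness it remains in $D^+$. Thus, the moduli spaces do not depend on which copy of each object is used, and the comparison functor is isomorphic to the identity. The argument for the $\Sigma^k_1$ is identical.
\end{proof}

As a consequence, there are isomorphisms $h^\pm(\cK L) \cong h^\pm(\cK(\phi L))$, natural in $L$. Combining them with Lemma \ref{th:detect} gives the following.

\begin{lemma}\label{th:invariance}
Consider objects $L$ of $\cF(\hat E)$ such that $p_4\cK L$ and $p_4\cK(\phi L)$ both vanish. For these, there are isomorphisms
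\[
p_3\cK L \cong p_3\cK(\phi L),
\]
natural with respect to the maps $\phi: \HF^*(L,L') \rightarrow \HF^*(\phi L,\phi L')$. The same holds with $(p_4,p_3)$ replaced by $(p_0,p_1)$. \qed
\end{lemma}

These isomorphisms do not involve weights. We will recover control of weights by applying them only to objects with $\End^0 = \bC$.

\subsection{Construction of the representation}\label{subsec:proof}
By Lemmas \ref{th:support} and \ref{th:invariance},
\[
p_1\cK(\phi\Sigma^k_2) \cong X^k[1], \qquad p_3\cK(\phi\Sigma^k_3) \cong X^k.
\]
By Lemma \ref{th:lift}, there are weighted representatives $P^k_\phi$ of $\cK(\phi\Sigma^k_2)$, and $Q^k_\phi$ of $\cK(\phi\Sigma^k_3)$, for which these isomorphisms have weight $0$. They are unique up to isomorphism of weight $0$. Define matrices $\rho(\phi)$ and $\rho'(\phi)$ by
\begin{equation}\label{eq:classes}
\begin{aligned}
& [p_1P^k_\phi] = -e_k, && [p_2P^k_\phi] = \rho(\phi)e_k, \\
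& [p_2Q^k_\phi] = -\rho'(\phi)e_k, && [p_3Q^k_\phi] = e_k.
\end{aligned}
\end{equation}
For $\phi = \mathrm{id}$, we have $P^k_\phi = S^k_2$ and $Q^k_\phi = S^k_3$, so both matrices are the identity. Both depend only on the class of $\phi$ in $\pi_0\Symp_c(E^*)$, since Lagrangian isotopies of simply-connected submanifolds are exact. By the last part of Lemma \ref{th:support}, $X^i_0 \cdot_q P^k_\phi = X^i_0 \cdot_q Q^k_\phi = 0$. In view of \eqref{eq:blocks}, this says that
\begin{equation}\label{eq:boundary}
B\rho(\phi) = B\rho'(\phi) = B.
\end{equation}

\begin{lemma}\label{th:unitary}
For $i<j$, one has $Q^i_\phi \cdot_q Q^j_\phi = A_{ij}$. Moreover, $\rho'(\phi)^* A \rho'(\phi) = A$.
\end{lemma}

\begin{proof}
For $i<j$, consider the weight-preserving map
\[
p_3: \Hom^*(Q^i_\phi,Q^j_\phi) \longrightarrow \Hom^*(X^i,X^j).
\]
For $\phi = \mathrm{id}$, it is an isomorphism by \eqref{eq:cones}. By the naturality in Lemma \ref{th:invariance}, it is then an isomorphism for every $\phi$. This proves the first statement.

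Next, $\Hom^*(S^k_4,Q^k_\phi) \cong \Hom^*(X^k[1],X^k) \neq 0$. By Lemma \ref{th:duality}, $w(\phi\Sigma^k_3) = w(\Sigma^k_4) = 1$. The same lemma now determines the remaining entries of the matrix $\Gamma_{ij} = Q^i_\phi \cdot_q Q^j_\phi$, and we find that
\[
\Gamma = A + (-1)^n q A^*.
\]
On the other hand, \eqref{eq:blocks} and \eqref{eq:classes} give
\[
\Gamma = \rho'(\phi)^*A\rho'(\phi) - \rho'(\phi)^*B + A.
\]
By \eqref{eq:ab} and \eqref{eq:boundary}, $\rho'(\phi)^*B = B$, and $A - B = (-1)^n qA^*$. Comparing the two expressions for $\Gamma$ completes the proof.
\end{proof}

In particular, $\rho'(\phi)$ is invertible, with inverse $A^{-1}\rho'(\phi)^*A$.

\begin{lemma}\label{th:product}
For all $\phi,\psi \in \Symp_c(E^*)$, one has $\rho(\phi\psi) = \rho'(\phi)\rho(\psi)$.
\end{lemma}

\begin{proof}
Fix $j$, and consider the Lagrangian sphere $L = \tau_{\Sigma^1_3} \cdots \tau_{\Sigma^m_3}(\psi\Sigma^j_2)$. Its image $\phi L$ is obtained from $\phi\psi\Sigma^j_2$ by Dehn twists along the spheres $\phi\Sigma^i_3$. Hence $\cK(\phi L)$ is represented by the weighted twisted complex
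\[
W_\phi = T_{Q^1_\phi} \cdots T_{Q^m_\phi}(P^j_{\phi\psi}).
\]
Likewise, $\cK L$ is represented by $W_{\mathrm{id}}$, where we keep the same $\psi$.

We compute the class of $p_3W_\phi$ by means of \eqref{eq:iterate}. In the pairing \eqref{eq:blocks} of $Q^i_\phi$ with $P^j_{\phi\psi}$, only sheet $2$ contributes, so
\[
Q^i_\phi \cdot_q P^j_{\phi\psi} = -e_i^* \rho'(\phi)^* A \rho(\phi\psi) e_j.
\]
By Lemma \ref{th:unitary}, the vector $c$ of coefficients in \eqref{eq:iterate} therefore satisfies $Ac = -\rho'(\phi)^*A\rho(\phi\psi)e_j$. Since $[p_3Q^i_\phi] = e_i$ and $[p_3P^j_{\phi\psi}] = 0$, we get
\begin{equation}\label{eq:third}
[p_3W_\phi] = -c = \rho'(\phi)^{-1}\rho(\phi\psi)e_j, \qquad [p_3W_{\mathrm{id}}] = \rho(\psi)e_j.
\end{equation}

Both $W_\phi$ and $W_{\mathrm{id}}$ are built from complexes whose support avoids sheet $4$. By Lemma \ref{th:invariance}, $p_3W_\phi \cong p_3W_{\mathrm{id}}$. Lemma \ref{th:push} applies to $Z = P^j_\psi$, and shows that
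\[
\End^0(p_3W_{\mathrm{id}}) \cong \HF^0(L,L) = \bC.
\]
So, by Lemma \ref{th:lift}(ii), the two classes in \eqref{eq:third} agree up to a power of $q$:
\[
\rho'(\phi)^{-1}\rho(\phi\psi)e_j = q^s \rho(\psi)e_j.
\]
Multiply by $B$ and use \eqref{eq:boundary}. This gives $Be_j = q^sBe_j$. Since $B_{jj} = 1 - (-1)^nq \neq 0$, it follows that $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Taking $\psi = \mathrm{id}$ in Lemma \ref{th:product} shows that $\rho = \rho'$. That lemma then says that $\rho$ is a homomorphism. Part (i) follows from \eqref{eq:boundary} and Lemma \ref{th:unitary}.

For a Lagrangian sphere $L \subset \hat E$, the class of $\cK L$ at $q=1$ is determined by the Euler characteristics of the first groups in \eqref{eq:thimbles}. These are the intersection numbers of $L$ with the thimbles, so that class is $[L] \in H_n(\hat E,F)$, written in the basis of thimbles; compare \cite[Theorem 1.17]{s15}. Now $[\phi\Sigma^k_2] = \phi_*[\Delta^k_2] - [\Delta^k_1]$. Together with \eqref{eq:classes}, this gives (ii).

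For (iii), let $L \subset E^*$ be a Lagrangian sphere. Choose a weighted representative $C$ of $\cK L$, and put $l = [p_2C]$. By Lemma \ref{th:support}, $C$ is supported on sheet $2$. Since $C \not\cong 0$, the group
\[
\Hom^*(S^i_3,C) \cong \Hom^*(X^i[1],p_2C)
\]
is nonzero for some $i$. By Lemma \ref{th:duality}, $w(L) = 1$, which means that $l^*Al = C \cdot_q C = 1 + (-1)^nq$. Finally, $T_C(S^k_2)$ represents $\cK(\tau_L\Sigma^k_2)$, and its component on sheet $1$ is $X^k[1]$ with the original weight. Hence we can take it to be $P^k_{\tau_L}$. Since $C \cdot_q S^k_2 = l^*Ae_k$, its class on sheet $2$ is $e_k - (l^*Ae_k)\,l$, as required.
\end{proof}

\subsection{Compound Du Val singularities}\label{subsec:examples}
It remains to prove Proposition \ref{th:cdv}, which we do by induction on the dimension. The inductive step is due to Seidel \cite[Theorem 1.12 and Remark 4.14]{s15}; it can also be read off from the preceding argument.

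\begin{lemma}\label{th:step}
In Setup \ref{th:setup}, every finite collection of Lagrangian spheres in $E$ admits weights.
\end{lemma}

\begin{proof}
Move the spheres into $E^*$ by the Liouville flow. By the maximum principle, the subcategories that they form in $\cF(E)$, $\cF(E^*)$ and $\cF(\hat E)$ are quasi-isomorphic. Their weighted representatives in $\Tw(\hat\cA)$ form a category of the required kind, and we have just seen that $w(L) = 1$ for each of them.
\end{proof}

\begin{lemma}\label{th:base}
In the Milnor fibre $M$ of an $ADE$ surface singularity, every finite collection of Lagrangian spheres admits weights.
\end{lemma}

\begin{proof}
The manifold $M$ is a plumbing of copies of $T^*S^2$ along the Dynkin tree. We use two known facts. First, the core spheres split-generate $\cF(M)$, because a power of the monodromy acts on closed graded Lagrangians by a nonzero shift; see \cite[Section 4c]{s00} and \cite[Corollary 5.8]{s08}. Secondly, their Floer cohomology algebra is the zigzag algebra of the tree, graded by path length, and that algebra is intrinsically formal over $\bC$; see \cite{el,lu} and \cite[Theorem 1.1]{lw}.

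Colour the vertices black and white, so that neighbours have different colours, and order the black ones first. Define a graded category $\cB'$, with the vertices as objects and with no higher operations, as follows. Besides the units, there is an endomorphism $t_v$ of degree $1$ at each vertex. For each edge from a black vertex $v$ to a white vertex $v'$, there are morphisms $x: v \rightarrow v'$ of degree $1$ and $y: v' \rightarrow v$ of degree $0$. The only nonzero products not involving units are $yx = t_v$ and $xy = t_{v'}$. Give weight $0$ to $x$, and weight $1$ to $y$ and $t_v$.

Apply the construction of Section \ref{sec:algebra} to $\cB'$, with $n=2$. This gives a directed category $\hat\cA'$, and weighted twisted complexes $S^v = S^v_1$. By \eqref{eq:cones}, the morphisms between the $S^v$ have the following basis in cohomology: the units; a class of degree $2$ and weight $1$ at each vertex; and a class of degree $1$ in each direction along each edge. The two compositions along an edge are nonzero, since they are represented by $\pm yx$ and $\pm xy$. After rescaling generators, which is possible because the graph is a tree, this is the zigzag algebra.

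By intrinsic formality, the subcategory with objects $S^v$ is quasi-isomorphic to that formed by the core spheres. By split-generation and Lemma \ref{th:lift}(iii), this extends to a cohomologically full and faithful functor $\cF(M) \rightarrow \Tw(\hat\cA')$. Each Lagrangian sphere $L$ then has a weighted representative. Its Floer cohomology with some core sphere is nonzero, so $w(L) = 1$ by Lemma \ref{th:duality}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:cdv}]
A general linear function on $\bC^{n+1}$ exhibits the Milnor fibre of $f$, up to deformation, as the total space of an exact Lefschetz fibration. Its fibre is the Milnor fibre of the restriction of $f$ to a general hyperplane; see \cite[Example 2.13]{s14}.

If $n=2$ and $f$ is of type $A$, that fibre is a cylinder, and all vanishing cycles are isomorphic to its core circle. The endomorphism algebra of that circle is a formal exterior algebra on one generator, to which we give weight $1$ \cite[Example 4.4]{s15}. If $n=3$, the fibre is the Milnor fibre of an $ADE$ surface, and Lemma \ref{th:base} applies. If $n>3$, the hyperplane section is again an isolated compound Du Val singularity. By induction its Milnor fibre is as in Setup \ref{th:setup}, so the vanishing cycles admit weights by Lemma \ref{th:step}.
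\end{proof}

\begin{thebibliography}{99}

\bibitem{agv}
V.~Arnold, S.~Gusein-Zade, and A.~Varchenko.
\emph{Singularities of differentiable maps, Volume II}.
Birkh\"auser, 1988.

\bibitem{avdek}
R.~Avdek.
Symplectic mapping class relations from pencil pairs.
arXiv:2404.08484.

\bibitem{el}
T.~Etg\"u and Y.~Lekili.
Koszul duality patterns in Floer theory.
\emph{Geom. Topol.}, 21:3313--3389, 2017.

\bibitem{evans}
J.~Evans.
Symplectic mapping class groups of some Stein and rational surfaces.
\emph{J. Symplectic Geom.}, 9:45--82, 2011.

\bibitem{givental}
A.~Givental.
Twisted Picard-Lefschetz formulas.
\emph{Funct. Anal. Appl.}, 22:10--18, 1988.

\bibitem{krw}
A.~Keating and O.~Randal-Williams.
On the order of Dehn twists.
\emph{New York J. Math.}, 29, 2023.

\bibitem{ksw}
A.~Keating, I.~Smith, and M.~Wemyss.
Splitting symplectic monodromy.
\emph{SIGMA}, 22, paper 080, 2026. arXiv:2601.20438.

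\bibitem{ks}
M.~Khovanov and P.~Seidel.
Quivers, Floer cohomology, and braid group actions.
\emph{J. Amer. Math. Soc.}, 15:203--271, 2002.

\bibitem{lu}
Y.~Lekili and K.~Ueda.
Homological mirror symmetry for Milnor fibers of simple singularities.
\emph{Algebr. Geom.}, 8, 2021. arXiv:2004.07374.

\bibitem{lw}
J.~Liu and Z.~Wang.
$A_\infty$-deformations of zigzag algebras via Ginzburg dg algebras.
arXiv:2301.06757.

\bibitem{oba}
T.~Oba.
A four-dimensional mapping class group relation.
arXiv:2106.10914.

\bibitem{reid}
M.~Reid.
Minimal models of canonical 3-folds.
In \emph{Algebraic varieties and analytic varieties}, Adv. Stud. Pure Math. 1, pages 131--180, 1983.

\bibitem{s00}
P.~Seidel.
Graded Lagrangian submanifolds.
\emph{Bull. Soc. Math. France}, 128:103--149, 2000.

\bibitem{s08}
P.~Seidel.
\emph{Fukaya categories and Picard-Lefschetz theory}.
European Math. Soc., 2008.

\bibitem{s12}
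P.~Seidel.
Lagrangian homology spheres in $(A_m)$ Milnor fibres via $\bC^*$-equivariant $A_\infty$-modules.
\emph{Geom. Topol.}, 16:2343--2389, 2012.

\bibitem{s14}
P.~Seidel.
Disjoinable Lagrangian spheres and dilations.
\emph{Invent. Math.}, 197:299--359, 2014.

\bibitem{s15}
P.~Seidel.
Picard-Lefschetz theory and dilating $\bC^*$-actions.
\emph{J. Topol.}, 8:1167--1201, 2015. Numbering refers to arXiv:1403.7571.

\bibitem{ss}
P.~Seidel and J.~Solomon.
Symplectic cohomology and $q$-intersection numbers.
\emph{Geom. Funct. Anal.}, 22:443--477, 2012.

\bibitem{wu}
W.~Wu.
Exact Lagrangians in $A_n$-surface singularities.
\emph{Math. Ann.}, 359:153--168, 2014.

\end{thebibliography}

\end{document}
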